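\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\Z{\mathbf Z}\def\R{\mathbf R}\def\Gm{\mathbf G_{\mathbf m}}\def\TT{\mathbf T}
\def\O{\mathcal O}\def\L{\mathcal L}\def\M{\mathcal M}\def\S{\mathcal S}
\def\X{\mathcal X}\def\D{\mathcal D}\def\F{\mathcal F}
\def\gr{\operatorname{gr}}\def\St{\operatorname{St}}
\def\Spec{\operatorname{Spec}}\def\pr{\operatorname{pr}}
\def\Hilb{\operatorname{Hilb}}
\newcommand{\claim}[2]{\medskip\noindent{\bf #1 Claim:} {\it #2}}

\title{Continuous linear series on reduced projective schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a projective fine moduli space of continuous linear series for every flat projective family with reduced, pure-dimensional geometric fibers. There is no restriction on the dimension, the number of components, the singularities or the characteristic. The space is an entire invariant Hilbert scheme: an invariant subscheme is a continuous linear series if and only if its invariant Hilbert polynomial is $1$. For two smooth curves meeting at one node we recover the space of Esteves, Nigro and Rizzo.
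\end{abstract}
\maketitle

\section{Introduction.}

Let $X$ be a reduced projective scheme of pure dimension. By a \emph{generalized linear series} we mean a torsion-free sheaf of rank one on $X$ together with a space of its sections. We call it \emph{nondegenerate} if on no component of $X$ do all these sections vanish. Each such series has a polytope. Informally, a \emph{continuous linear series} is a finite collection of nondegenerate series, closed under specialization, whose polytopes tile a fixed open simplex. We show that these collections form a projective scheme, also when $X$ varies in a family.

Limit linear series were introduced by Eisenbud and Harris \cite{EH} for curves of compact type. Osserman \cite{Oss1} gave a functorial compactification for curves with two components, and Lieblich and Osserman \cite{LO} treated arbitrary families of compact type. Osserman \cite{Oss2} also developed a theory for other nodal curves, which depends on auxiliary data coming from a smoothing. Amini and Esteves \cite{AE} proved that the limits of a linear series along a degeneration to a nodal curve give tilings by polymatroids. Foundations for a logarithmic approach appear in \cite{BCW}.

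The closest work is that of Esteves, Nigro and Rizzo \cite{ENR}, who introduced continuous linear series on a union of two smooth curves meeting at one node. They proved that these are represented by a projective scheme, open and closed in a Hilbert scheme of $\Gm$-invariant subschemes; see \cite{ENR}, Thm.~4.3. They proposed an extension to all nodal curves, and pointed out that their chains of rational curves would have to be replaced by unions of toric varieties.

Our Theorem~\ref{main} gives the extension to every flat projective family with reduced, pure-dimensional geometric fibers over a Noetherian base. The fibers may have any dimension and any singularities. The moduli space is projective, commutes with base change, and is open and closed in an invariant Hilbert scheme. Moreover it is the \emph{whole} part of that Hilbert scheme where the invariant Hilbert polynomial equals $1$, with no connectedness condition. (This polynomial counts invariant sections, so it is not the one used in \cite{ENR}.) Proposition~\ref{limits} shows that a degenerating linear series converges to the collection of all its nondegenerate limits. Theorem~\ref{compare} identifies our scheme with that of \cite{ENR} for their curve.

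Keeping only nondegenerate series is what makes the construction finite: their stack has a smooth atlas which is a \emph{projective} scheme. The main step is then Theorem~\ref{rigid}, which recovers reducedness and the tiling from numerical information.

Several ideas are borrowed. The polytopes are a version of the mixed polytopes of \cite{AE}. The atlas is built from Koll\'ar's husks \cite{Kol}, and plays the role of the visible contour of Kapranov \cite{Kap}, Lafforgue \cite{Laf}, and Hacking, Keel and Tevelev \cite{HKT}. Our local condition is the one defining toric Hilbert schemes \cite{HS}. That unimodularity forces reducedness goes back to Sturmfels \cite{St}; for Grassmannians see \cite{Kap}, Lem.~1.5.3, and \cite{HKT}, Thm.~3.7.

Reducedness of the fibers cannot be dropped; see Remark~\ref{conic}. We do not claim that every continuous linear series is a limit, and we prove no dimension estimate.

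\section{Continuous linear series}

\textbf{Fix} a Noetherian scheme $B$ and a flat projective morphism $\pi\colon\X\to B$, with a relatively very ample sheaf $\O(1)$. \textbf{Assume} the geometric fibers are reduced of pure dimension $e\geq1$. \textbf{Fix} an upper bound $c$ for their degrees, a polynomial $p$ and an integer $r\geq0$. Throughout, $X$ is a fiber over an algebraically closed field $k$, with irreducible components $X_v$, $v\in I$. Thus $|I|\leq c$.

\subsection{Generalized linear series}

A \emph{series} on $X$ is a pair $x=(F,V)$, where $F$ is a coherent sheaf with Hilbert polynomial $p$, pure of dimension $e$ and of rank one on each $X_v$, and $V\subseteq H^0(F)$ has dimension $r+1$. A \emph{family of series} over a $B$-scheme is a flat family $F$ of such sheaves, a locally free sheaf $V$ of rank $r+1$, and a map $V\to\pi_*F$ inducing a series on each geometric fiber.

A section of $F$ is \emph{regular} if it is nonzero at every generic point of $X$. A series is \emph{nondegenerate} if $V$ contains a regular section, or equivalently if $V$ vanishes identically on no $X_v$. These conditions are open. Let $\M$ be the algebraic stack over $B$ of nondegenerate series, and $\M_X$ its fiber.

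The algebra $\operatorname{End}(x)$ is a finite-dimensional subalgebra of $\prod k(X_v)$, hence of $k^I$. So $x=\bigoplus_{Z\in\Pi}x_Z$ for a partition $\Pi$ of $I$, with $\operatorname{Aut}(x)=\Gm^\Pi$.

A pair $(F,s)$ with $s$ regular is a husk of $\O_\X$. By \cite{Kol}, Cor.~12, the husks with Hilbert polynomial $p$ of a $B$-flat coherent sheaf on $\X$ have a fine moduli space, which is a proper algebraic space over $B$. Let $Q$ be this space for $\O_\X$.

\subsection{The polytopes}

For $Z\subseteq I$, let $F_Z\subseteq F$ consist of the sections vanishing at the generic points of the components not in $Z$, and put $V_Z:=V\cap H^0(F_Z)$. The sheaves $F$ of nondegenerate series form a bounded family, as $Q$ is of finite type. So do the $F_Z$, by generic flatness and Noetherian induction. \textbf{Fix} $m\geq0$ such that all of them are $m$-regular. Put $h:=p(m)$ and $U:=H^0(F(m))$. \textbf{Fix} an integer $N>ch$. Writing $\theta(Z):=\sum_{v\in Z}\theta_v$, define
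\begin{align*}
\mu_x(Z)&:=N\dim V_Z+h^0(F_Z(m)),\\
P_x&:=\{\theta\in\R^I\mid\theta(I)=N(r+1)+h,\ \theta(Z)\geq\mu_x(Z)\text{ for all }Z\},\\
\Omega&:=\{\theta\in\R^I\mid\theta(I)=N(r+1)+h,\ \theta_v>h\text{ for all }v\}.
\end{align*}
We denote relative interiors by $P^\circ$, and the cone generated by $P-\theta$ by $T_\theta P$.

Let $x$ be nondegenerate. For $\lambda\in\Z^I$ put $Z_j:=\{v\mid\lambda_v\geq j\}$ and
\[
\gr_\lambda x:=\bigoplus_j\big(F_{Z_j}/F_{Z_{j+1}},\,V_{Z_j}/V_{Z_{j+1}}\big).
\]
This is a series, possibly degenerate. The function $\mu_x$ is supermodular, so the standard theory of base polytopes (\cite{Fu}, \S3) gives the following. The polytope $P_x$ is nonempty. The minimum of $\lambda$ on it is
\[
\lambda(x):=\sum_jj\,\big(\mu_x(Z_j)-\mu_x(Z_{j+1})\big),
\]
attained exactly where $\theta(Z_j)=\mu_x(Z_j)$ for all $j$. That face is the polytope of the function $Y\mapsto\sum_j\big(\mu_x((Y\cap Z_j)\cup Z_{j+1})-\mu_x(Z_{j+1})\big)$. Since $H^1(F_Z(m))=0$ for all $Z$, this function is $\mu_{\gr_\lambda x}$. Hence \emph{$P_{\gr_\lambda x}$ is the face of $P_x$ on which $\lambda$ is minimal.}

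\begin{prop}\label{window}
The series $y=\gr_\lambda x$ is nondegenerate if and only if $P_y$ meets $\Omega$.
\end{prop}

\begin{proof}
If the sections of $y$ vanish on $X_v$, then $\mu_y(I-\{v\})\geq N(r+1)$, so $\theta_v\leq h$ on $P_y$. If $y$ is nondegenerate, then $\mu_y(I-\{v\})\leq Nr+h$, so for each $v$ some point of $P_y$ has $\theta_v\geq N$. All coordinates are nonnegative on $P_y$. So the average of these points has all coordinates at least $N/c>h$.
\end{proof}

\subsection{The functor}

The \emph{members} of a closed substack $\S\subseteq\M_X$ are the isomorphism classes of its $k$-points.

\begin{defn}\label{cls}
A \emph{continuous linear series} on $X$ is a reduced closed substack $\S\subseteq\M_X$ such that the sets $P_x^\circ\cap\Omega$, indexed by the members $x$, partition $\Omega$. The functor $\mathfrak G^r_p(\X/B)$ assigns to a locally Noetherian $B$-scheme $B'$ the set of closed substacks of $\M\times_BB'$ which are flat over $B'$ and whose geometric fibers are continuous linear series.
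\end{defn}

By Proposition~\ref{window} these sets are nonempty, so distinct members have distinct functions $\mu_x$. The number of members is therefore at most a constant $\kappa$ independent of the fiber. We shall see that the definition does not depend on $m$ or $N$.

\section{Parametrization of generalized linear series}

\subsection{The space of pointed series}

Let $H$ parameterize the triples $(F,V,s)$, where $(F,V)$ is a series and $s\in V$ is regular. There is a coherent sheaf $\mathcal N$ on $Q$ whose maps to $\O$ are, after any base change, the sections of $F$ (\cite{EGA}, III.7.7.6). The section $s$ gives a surjection $\mathcal N\to\O_Q$, and $H$ is the Grassmannian of rank-$r$ quotients of its kernel. So $H$ is a proper algebraic space over $B$.

Also, $H$ is an open subspace of the vector bundle $V$ over $\M$, and meets every fiber. Thus $H\to\M$ is smooth and surjective with irreducible fibers. Let $\pr_1,\pr_2\colon H\times_\M H\to H$ be the projections. Closed substacks $\S\subseteq\M$ correspond to closed subspaces $S\subseteq H$ which are \emph{invariant}, meaning $\pr_1^{-1}S=\pr_2^{-1}S$. The correspondence preserves flatness, reducedness and connectedness.

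\subsection{The action}

On the smooth locus of $\pi$, the sheaf $F$ of a family is perfect, and is invertible outside a set of codimension at least two in each fiber. The isomorphism of $F$ with $\det F$ outside that set therefore extends uniquely to a map $F\to\det F$, compatible with base change. For a section $q$ of the smooth locus we obtain an invertible sheaf $\L_q:=q^*\det F$ on $\M$, in which sections of $F$ can be evaluated.

Choose $m'\geq m+c$ such that, on all geometric fibers, $\O(m'-m)$ has no higher cohomology and the kernels of $U\otimes\O(-m)\to F$ are $m'$-regular. Suppose $B$ is affine. A \emph{marking} consists of sections $q_1,\dots,q_n$ of the smooth locus, with trivializations of the $q_i^*\O(1)$, such that $H^0(F(m'))\to\bigoplus\L_{q_i}$ is injective for every nondegenerate series on every geometric fiber.

Over a separably closed field markings exist, by Noetherian induction on $H$. Sections marking one fiber mark the nearby fibers, since $H$ is proper. So markings exist \'etale locally on $B$. \textbf{Fix} one. In each degree at least $c$ there is a form vanishing on all components but a given $X_v$. Multiplying by such a form shows that a section of $F$ or $F(m)$ vanishing at all the $q_i\in X_v$ vanishes on $X_v$. In particular, each $X_v$ contains some $q_i$.

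Let $E$ parameterize nondegenerate series with a \emph{framing}, that is, isomorphisms $\tau_i\colon\L_{q_i}\to\O$. Framed series have no automorphisms, so $E$ is an algebraic space of finite type. The torus $\TT:=\Gm^n$ acts by scaling the $\tau_i$, and $\M=[E/\TT]$. The diagonal acts trivially, so weights of functions lie in $\Lambda:=\{\chi\in\Z^n\mid\sum\chi_i=0\}$. Put
\[
\D:=(\det V)^{-N}\otimes(\det U)^{-1},\qquad
\L(l,a):=\D^{l}\otimes\bigotimes_i\L_{q_i}^{a_i}\quad(l\geq1,\ a\in\Z^n).
\]
The sections of the $\L(l,a)$ on $\M$ are the semi-invariant sections of $\D^l$ on $E$.

\begin{prop}\label{ample}
The space $E$ is a scheme, and $\D$ is ample on it.
\end{prop}

\begin{proof}
Evaluation makes $V$ and $U$ subbundles of $\O^n$. This gives a map $\varepsilon$ from $E$ to a product of two Grassmannians, and $\D$ is the pullback of an ample sheaf. It is enough to show that $\varepsilon$ is quasi-affine.

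For $J\subseteq\{1,\dots,n\}$ let $O_J$ be the open set of pairs $(V,U)$ satisfying three conditions: both project injectively to $\O^J$; no coordinate in $J$ vanishes on $U$; and the coordinatewise product $U\otimes\pi_*\O(m'-m)\to\O^J$ has rank at least $p(m')$. The $O_J$ cover the image of $\varepsilon$, as one sees by taking for $J$ the coordinates not vanishing on $U$.

Over $O_J$ the sheaf $\pi_*F(m')$ is a subbundle of $\O^J$. So the kernel of the product generates the relations of $U\otimes\O(-m)\to F$, and $U\subseteq\O^J$ determines $F$. It determines $\tau_j$ for $j\in J$, because $U\to\L_{q_j}$ is onto. Finally, $\pi_*F\to\O^J$ is injective, so $V\subseteq\O^J$ determines the series. This holds over any base. Thus $\varepsilon^{-1}(O_J)$ is a torus torsor, given by the remaining $\tau_i$, over a space with a finite-type monomorphism to a product of Grassmannians of $\O^J$. Such a monomorphism is quasi-affine. Hence so is $\varepsilon^{-1}(O_J)\to O_J$.
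\end{proof}

On a fiber $X$, define $\sigma\colon\R^n\to\R^I$ by $\sigma(a)_v:=\sum_{q_i\in X_v}a_i$. The \emph{center} of $(l,a)$ is $\sigma(a)/l$, and $(l,a)$ is \emph{admissible} if its center lies in $\Omega$. A \emph{chart} is an affine open set $E_g=\{g\neq0\}$, where $g\in H^0(\M,\L(l,a))$ and $(l,a)$ is admissible on every geometric fiber.

\begin{prop}\label{charts}
Let $u\in E$ lie over $b\in B$. After shrinking $B$ around $b$, any given invariant open neighborhood of $u$ contains a chart containing $u$.
\end{prop}

\begin{proof}
Proposition~\ref{ample} provides $g$ with all the properties except admissibility. Choose a Pl\"ucker coordinate $\Delta$ of $U$ which is nonzero at $u$. For each component $X_v$ of the geometric fiber, choose a Pl\"ucker coordinate $\Delta_v$ of $V$ which is nonzero at $u$ and involves a point of $X_v$. The center of $\prod_v(\Delta_v^N\Delta)$ has all coordinates at least $N/c>h$. Multiplying $g$ by a high power of this product gives admissibility at $b$.

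The condition that $q_i$ and $q_j$ lie on the same component is open on $B$ (\cite{EGA}, IV.15.6.5, applied to the smooth locus). So near $b$ each coordinate of the center is a nonempty sum of coordinates of the center at $b$, and admissibility persists.
\end{proof}

\subsection{Orbits}

Let $B=\Spec k$. We identify series with $\TT$-orbits, and write $y\leq x$ if $y$ is in the closure of $x$ in $\M_X$. For $x$ in a chart $W$, let $C_x\subseteq\Lambda_\R$ be the cone generated by the weights of the homogeneous functions on $W$ which are nonzero at $x$.

We recall some facts on torus actions on affine schemes. A one-parameter subgroup has a limit in $W$ at $x$ if and only if it is nonnegative on $C_x$. Every orbit $y\leq x$ in $W$ is such a limit, and $y\mapsto C_y$ is a bijection from these orbits to the faces of $C_x$. If $z$ has weight $\chi$ and $z(x)\neq0$, then $x$ is closed in $W_z$ if and only if $\chi\in C_x^\circ$. Finally, invariant functions separate closed orbits.

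\begin{prop}\label{cones}
Let $x$ be a nondegenerate series.
\begin{enumerate}
\item Let $(l,a)$ be admissible with center $\theta$. Let $g$ be a section of $\L(l,a)$ on a closed substack containing $x$, with $g(x)\neq0$. Then $\theta\in P_x$. Moreover, $\gr_\lambda x$ is a nondegenerate series at which $g\neq0$ if and only if $\langle\lambda,\theta\rangle=\lambda(x)$.
\item In a chart with center $\theta$ containing $x$, we have $C_x=\sigma^{-1}(T_\theta P_x)$.
\item The map $y\mapsto P_y$ is a bijection from $\{y\mid y\leq x\}$ to the set of faces of $P_x$ meeting $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
The Rees modules $\bigoplus_jt^{-j}F_{Z_j}$ and $\bigoplus_jt^{-j}V_{Z_j}$ form a family of series over $\mathbf A^1$, with fiber $\gr_\lambda x$ at $0$ and $x$ elsewhere. It is framed by the $t^{\lambda_v}\tau_i$, for $q_i\in X_v$. Suppose $\gr_\lambda x$ is nondegenerate. Then it is the limit of $x$ under the one-parameter subgroup $\lambda\circ\sigma$. The pullback of $g$ to $\mathbf A^1$ has order
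\begin{equation}\label{order}
l\big(\langle\lambda,\theta\rangle-\lambda(x)\big)
\end{equation}
at $0$, so this number is nonnegative.

Suppose $\theta\notin P_x$. A segment from a point of $P_x\cap\Omega$ to $\theta$ leaves $P_x$ at a point $\theta'\in\Omega$. Some defining inequality of $P_x$ is an equality at $\theta'$ and fails at $\theta$. For the corresponding $\lambda$, the series $\gr_\lambda x$ is nondegenerate by Proposition~\ref{window}, while \eqref{order} is negative. Hence $\theta\in P_x$. If $\langle\lambda,\theta\rangle=\lambda(x)$, then $\theta\in P_{\gr_\lambda x}$, so $\gr_\lambda x$ is nondegenerate. Now \eqref{order} proves (1).

Conversely, suppose a one-parameter subgroup of $\TT$ has a limit at $x$ in $E$. We get a $\Gm$-equivariant flat family over $\mathbf A^1$, which is the Rees family of a filtration of $F$. Its graded pieces are pure, so its steps are of the form $F_{Z_j}$. As the framing extends, the subgroup is the corresponding $\lambda\circ\sigma$. By (1), the subgroups with a limit in the chart are thus the $\lambda\circ\sigma$ with $\lambda\geq0$ on $T_\theta P_x$. Dualizing gives (2).

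Each face meeting $\Omega$ is the polytope of a nondegenerate $\gr_\lambda x\leq x$. Conversely, let $y\leq x$. A chart around $y$ contains $x$, so $y=\gr_\lambda x$ for some $\lambda$. If $y'=\gr_{\lambda'}x$ has the same polytope as $y$, then $y'$ lies in that chart by (1), and $C_{y'}=C_y$ by (2). So $y'=y$, which proves (3).
\end{proof}

\section{Representability}

\subsection{The invariant Hilbert scheme}

Let $B$ be arbitrary again.

\begin{prop}
The space $H$ is a projective scheme over $B$.
\end{prop}

\begin{proof}
Consider first a geometric fiber $H_X$. The $\L_q$, for smooth points $q$ of $X$ on a given $X_v$, are algebraically equivalent. They are nef, because on any curve in $H_X$ the section $s(q)$ is not identically zero for general $q\in X_v$. Put
\[
\mathcal A:=\bigotimes_{i=0}^e\big(\det\pi_*F(m+i)\big)^{(-1)^{e-i}\binom ei}.
\]
By the Koszul resolution, $\mathcal A$ restricts on $H_X$ to $\bigotimes\L_q$, where $q$ runs over a general zero-dimensional linear section of $X$. That section meets every component.

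Choose a marking of $X$. Consider the sections $g'=g\prod_vs(q_{i_v})$, where $E_g$ is a chart and $q_{i_v}\in X_v$. The locus $g'\neq0$ in $H_X$ is the quotient of an affine scheme by a free action of $\TT$, so it is an affine scheme. Finitely many of these loci cover $H_X$. Let $\mathcal H$ be the class of $\D\otimes\mathcal A^j$. For $j\gg0$ each of the classes $l\mathcal H-\operatorname{div}(g')$ is nef, where $l$ is the exponent of $\D$ in $g$.

Let $Y\subseteq H_X$ be a closed integral subscheme of dimension $i>0$. Some $g'$ is not identically zero on $Y$, and it has zeros there since $Y$ is not affine. Taking $i=1$ shows that $\mathcal H$ is nef. Then
$l\,\mathcal H^{i}\cdot Y\geq\mathcal H^{i-1}\cdot\operatorname{div}(g'|_Y)>0$
by induction on $i$. So $\mathcal H$ is ample on $H_X$, by the Nakai--Moishezon criterion.

Ampleness is open on the base for proper algebraic spaces, and it persists when $j$ grows because $\mathcal A$ is nef on the fibers. As $B$ is quasi-compact, one $j$ works over all of $B$.
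\end{proof}

\begin{prop}
The invariant subschemes of $H$ are parameterized by a closed subscheme $\Hilb^{\rm inv}_{H/B}\subseteq\Hilb_{H/B}$.
\end{prop}

\begin{proof}
Let $S$ be the universal subscheme. By symmetry, invariance means $\pr_1^{-1}S\subseteq\pr_2^{-1}S$. Over a small affine open set $\Spec R\subseteq S$, the scheme $\pr_1^{-1}S$ is open in $\mathbf A^{r+1}_R$ and contains the locus $f\neq0$ for a polynomial $f$ having a unit coefficient. This locus stays schematically dense after any base change. On it, the ideal of $\pr_2^{-1}S$ is generated by polynomials, and the inclusion holds over an $R$-algebra exactly when their coefficients vanish there. This defines a closed subscheme $S'\subseteq S$, and invariance means $S'=S$. That is a closed condition on the base, as $S$ is flat and projective over it.
\end{proof}

\subsection{First main theorem}

For a closed substack $\S$ and a chart $W$, let $A=\bigoplus_{\chi\in\Lambda}A_\chi$ be the coordinate ring of the preimage of $\S$ in $W$. We say $\S$ has \emph{multiplicity one} on $W$ if $\dim_kA_\chi=1$ for all $\chi\in\Lambda$.

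\begin{thm}\label{rigid}
Fix a marking of $X$. For a closed substack $\S\subseteq\M_X$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\S$ is a continuous linear series.
\item[(b)] $\S$ is nonempty, connected, and covered by charts on which it has multiplicity one.
\item[(c)] $h^0(\S,\L(l,a))=1$ for all admissible $(l,a)$.
\item[(d)] There is $l_0$ such that $h^0(\S,\L(l,a))=1$ for all admissible $(l,a)$ with $l\geq l_0$.
\end{enumerate}
If they hold, $\S$ has multiplicity one on every chart it meets.
\end{thm}

We prove this in Section~\ref{rigidity}. Sections on $\S$ are invariant sections on $S$, so we express (d) by saying that $S$ has \emph{invariant Hilbert polynomial $1$}.

By (c), being continuous is unaffected by extension of $k$. It is also independent of $m$ and $N$. Indeed, if $\S$ has finitely many members, the \emph{star} $\St(x):=\{y\in\S\mid y\geq x\}$ is the smallest open neighborhood of $x$ in $\S$. By Proposition~\ref{charts} it is cut out on $\S$ by a chart. Given two choices of $(m,N)$, take a marking valid for both. If $\S$ is continuous for the first, the rings of the stars have one-dimensional weight spaces, so (b) holds for the second.

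\begin{thm}\label{main}
The functor $\mathfrak G^r_p(\X/B)$ is represented by a projective $B$-scheme $G^r_p(\X/B)$, whose formation commutes with base change. This scheme is open and closed in $\Hilb^{\rm inv}_{H/B}$, and parameterizes all the invariant subschemes with invariant Hilbert polynomial $1$.
\end{thm}

\begin{proof}
Let $G\subseteq\Hilb^{\rm inv}_{H/B}$ be the set of points whose geometric fibers are continuous. By Definition~\ref{cls} and Theorem~\ref{rigid}, it is enough to show that $G$ is open, is stable under specialization, and involves finitely many ordinary Hilbert polynomials.

For the first two assertions we may change base. So let $B=\Spec R$, with a marking, and let $\S\subseteq\M$ be closed and flat over $R$. For each chart, $A_0$ is a finitely generated $R$-algebra, and each $A_\chi$ is a finite $A_0$-module, flat over $R$.

\emph{Openness.} Suppose the fiber over $b$ is continuous. Shrink $B$ and cover that fiber by charts meeting it. For each of them, $\Spec A_0\to B$ is flat and its fiber over $b$ is one reduced rational point. So it is \'etale on a connected neighborhood $O$ of that point. On $O$ each $A_\chi$ is then flat over $A_0$, hence locally free, and its rank is one since this is so at that point.

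The preimages of the sets $O$ define an open subset of $S$ containing $S_b$. By properness it contains the geometric fibers $S_{b'}$ for $b'$ near $b$. A point of $O_{b'}$ is isolated and reduced. Inverting an invariant function that isolates it gives a chart, with the same center, on which $\S_{b'}$ has multiplicity one. Also, $S_{b'}$ is nonempty by flatness, and connected by semicontinuity of $h^0(\O)$. So (b) holds near $b$.

\emph{Specialization.} Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. Suppose the geometric generic fiber is continuous. Take a chart meeting the special fiber of $\S$. By flatness it meets the generic fiber, so each $A_\chi\otimes K$ has dimension one. Thus $R\subseteq A_0\subseteq K$. Since $A_0\otimes k\neq0$, we get $A_0=R$. Each $A_\chi$ is then finite and flat over $R$, so it is free of rank one.

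The special fiber of $S$ is nonempty and connected, because $S$ is flat and proper with geometrically connected generic fiber. Hence it satisfies (b).

\emph{Boundedness.} The subscheme of $H$ attached to a continuous series is the reduced closure of $\bigcup_i\pr_2(\pr_1^{-1}(u_i))$, for some geometric point $(u_1,\dots,u_\kappa)$ of the $\kappa$-fold fiber power of $H$. This closure is the schematic image of a smooth scheme. Over a dense open subset of any integral subscheme of the fiber power, such closures are therefore the fibers of one flat family, by generic flatness and \cite{EGA}, IV.9.5.3 and IV.9.7.7. By Noetherian induction they have finitely many Hilbert polynomials.
\end{proof}

\section{Rigidity}\label{rigidity}

We prove Theorem~\ref{rigid} in eight claims. In the first three, $A$ is the ring of $\S$ on a chart $W$. By a \emph{root} we mean a difference $\mathbf e_i-\mathbf e_j$ of two standard basis vectors of $\Z^n$, possibly zero.

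\claim{First}{If $A_0=k$, then $A$ is generated by elements whose weights are roots.}

\begin{proof}
There is a unique closed orbit $x=\bigoplus_{Z\in\Pi}x_Z$. Let $\mathfrak m\subseteq A$ be its ideal. Homogeneous elements outside $\mathfrak m$ are units. We have $A/\mathfrak m\cong k[\Lambda_x]$, where $\Lambda_x$ is the group of characters trivial on $\operatorname{Aut}(x)=\Gm^\Pi$. This group is generated by the roots $\mathbf e_i-\mathbf e_j$ with $q_i,q_j$ in the same block of $\Pi$.

The fiber of $\mathfrak m/\mathfrak m^2$ at a point of the orbit is dual to an $\operatorname{Aut}(x)$-submodule of the space $\operatorname{Def}(x)$ of first-order deformations of $x$. There is an equivariant exact sequence
\[
\operatorname{Hom}(V,H^0(F)/V)\longrightarrow\operatorname{Def}(x)\longrightarrow\operatorname{Ext}^1(F,F).
\]
On the outer terms $\Gm^\Pi$ acts through the characters $t_Z/t_{Z'}$, which are restrictions of roots. Multiplying by units, we obtain generators of $\mathfrak m/\mathfrak m^2$ whose weights are roots.

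Let $A'$ be the subalgebra generated by all elements of root weight. We have shown that $A=A'+\mathfrak m^j$ for every $j$. By Krull's theorem the support of $\bigcap\mathfrak m^j$ misses $x$. Being closed and invariant, it is empty. Each $A_\chi$ is finite-dimensional, so $A_\chi\cap\mathfrak m^j=0$ for large $j$. Hence $A=A'$.
\end{proof}

\claim{Second}{If $A_0=k$, then $A_{j\chi}$ is spanned by products of $j$ elements of $A_\chi$. In particular, if $y$ is a member in $W$ and $\chi\in C_y\cap\Lambda$, some element of $A_\chi$ is nonzero at $y$.}

\begin{proof}
Consider a monomial of weight $j\chi$ in generators of root weight, with exponent vector $\nu$. The real vectors $\nu'$ of weight $\chi$ with $0\leq\nu'\leq\nu$ form a polytope containing $\nu/j$. A matrix whose columns are roots is totally unimodular, so this polytope has an integral point. Thus the monomial has a factor of weight $\chi$, and we conclude by induction. For the last assertion, some $A_{j\chi}$ has an element which is nonzero at $y$.
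\end{proof}

\claim{Third}{If $\dim A_\chi\leq1$ for all $\chi$, then $\S$ has finitely many members $y$ in $W$, and the $C_y^\circ$ are pairwise disjoint. If $\dim A_\chi=1$ for all $\chi$, then $A$ is reduced and the $C_y^\circ$ partition $\Lambda_\R$.}

\begin{proof}
If $C_y^\circ$ and $C_{y'}^\circ$ meet, they share a lattice point $\chi$. A generator $z$ of $A_\chi$ is nonzero at $y$ and $y'$, by the Second Claim. Both orbits are closed in $\Spec A_z$, and $(A_z)_0=k$. So $y=y'$. The cones are generated by roots, so they are finite in number.

Suppose all the dimensions are one. If $z$ spans $A_\chi$, then $z^j$ spans $A_{j\chi}$, so $z$ is not nilpotent. The nilradical is homogeneous, hence zero. Also, $z$ is nonzero at some $y$, so $\chi\in C_y$. The finitely many closed cones $C_y$ thus cover $\Lambda$, and hence $\Lambda_\R$. Each face of one of them is another of them, so their relative interiors cover as well.
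\end{proof}

\claim{Fourth}{If {\rm(a)} holds, then $\S$ has multiplicity one on every chart it meets, and {\rm(b)} holds.}

\begin{proof}
Let $W$ have center $\theta$ and meet $\S$. A closed orbit of $\Spec A$ has a linear cone. By Proposition~\ref{cones}(2), it is the unique member $x$ with $\theta\in P_x^\circ$. As $A$ is reduced, $A_0=k$. Any member $y$ with $\theta\in P_y$ specializes to $x$, by Proposition~\ref{cones}(3), and so lies in $W$. Thus the members in $W$ are exactly those with $\theta\in P_y$. By (a), the $C_y^\circ$ partition $\Lambda_\R$.

Let $\chi\in\Lambda$, and let $y$ be the member with $\chi\in C_y^\circ$. If $0\neq z\in A_\chi$, then $\Spec A_z$ is nonempty, and its closed orbit can only be $y$. So evaluation at a point of $y$ is injective on $A_\chi$. It is nonzero by the Second Claim. Hence $\dim A_\chi=1$.

Suppose $\S$ is a disjoint union of two nonempty closed substacks. For each, take the union of the $P_y\cap\Omega$ over its members. By Proposition~\ref{cones}(3) and (a), we get two disjoint nonempty closed sets covering the convex set $\Omega$. This is impossible, so $\S$ is connected.
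\end{proof}

\claim{Fifth}{{\rm(b)} implies {\rm(a)}.}

\begin{proof}
By the Third Claim and quasi-compactness, $\S$ is reduced and has finitely many members. For $\theta\in\Omega$ let $\Sigma(\theta)$ be the set of members $x$ with $\theta\in P_x^\circ$.

Let $x\in\Sigma(\theta)$. Take a chart around $x$ with multiplicity one, and let $\theta_0$ be its center. By the Third Claim and Proposition~\ref{cones}(2), the cones $T_{\theta_0}P_y$ of the members in the chart form a complete fan. The vector $\theta-\theta_0$ is in the relative interior of the cone of $x$. The cones containing it are those with $y\geq x$, and their tangent cones at it are the $T_\theta P_y$. Therefore:
\begin{equation}\label{star}
\text{the sets $(T_\theta P_y)^\circ$, for $y\in\St(x)$, partition }\{\zeta\in\R^I\mid\zeta(I)=0\}.
\end{equation}

Let $\theta'$ be close to $\theta$. Each $y\in\Sigma(\theta')$ has $\theta\in P_y$, so it specializes to exactly one element of $\Sigma(\theta)$. By \eqref{star}, the resulting map $\Sigma(\theta')\to\Sigma(\theta)$ is bijective. These maps are compatible with composition, since specialization is transitive. So the $\Sigma(\theta)$ are the fibers of a covering space of $\Omega$, which is trivial because $\Omega$ is convex.

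Each member $x$ belongs to a single sheet, since $P_x^\circ\cap\Omega$ is convex and nonempty. If $x\leq y$, then $x$ and $y$ belong to the same sheet. So the sheets divide $\S$ into disjoint closed sets. As $\S$ is nonempty and connected, there is exactly one sheet. This is (a).
\end{proof}

Suppose now that $\dim A_\chi\leq1$ for all charts and all $\chi$, so that $\S$ has finitely many members. Let $\L=\L(l,a)$ be admissible with center $\theta$. For each member $w$, choose a chart cutting out $\St(w)$ on $\S$. Its center $\theta_w$ lies in $P_w^\circ$, because $w$ is closed in it.

Choose also a monomial in the Pl\"ucker coordinates which is a section of some $\L(l,a_w)$ and is nonzero at $w$, hence on $\St(w)$. It identifies $H^0(\St(w),\L^j)$ with $A_{j\chi_w}$, where $\chi_w:=a-a_w$. A suitable ratio of powers of this monomial and of the section defining the chart is a unit of $A$. So $\sigma(a_w)/l-\theta_w$ is parallel to $P_w$. Hence, for $y\in\St(w)$,
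\begin{equation}\label{chi}
\chi_w\in C_y\iff\theta-\theta_w\in T_{\theta_w}P_y,
\end{equation}
and likewise for relative interiors.

\claim{Sixth}{In this situation, let $x$ be a member with $\theta\in P_x^\circ$. Then some power of $\L$ has a section on $\S$ whose nonvanishing locus is $\St(x)$. If $\S$ is reduced, $\L$ itself has one.}

\begin{proof}
If $\St(w)\cap\St(x)$ is empty, put $z_w:=0$. Otherwise take $y$ in it, and let $y_0\leq y$ correspond to the smallest face of $P_y$ containing $\theta$ and $\theta_w$. Then $y_0\geq w$ and $y_0\geq x$, and $\chi_w\in C_{y_0}^\circ$ by \eqref{chi}. By the Second Claim, $A_{\chi_w}$ has a generator $z_w$ which is nonzero at $y_0$. The unique closed orbit in its nonvanishing locus is $y_0$, so that locus is $\St(y_0)$. It contains $y$ and is contained in $\St(w)\cap\St(x)$. As $y$ was arbitrary, it equals $\St(w)\cap\St(x)$.

View $z_w$ as a section of $\L$ on $\St(w)$. Invariant functions on its nonvanishing locus are constant, so we may rescale it to agree there with $z_x$. On $\St(w)\cap\St(w')$, the sections $z_w$ and $z_{w'}$ now have the same nonvanishing locus and agree on it. If $\S$ is reduced, they are equal. In general $z_w-z_{w'}$ is killed by $z_w^j$ and $z_{w'}^j$ for large $j$, whence $z_w^{2j}=z_{w'}^{2j}$. So these powers glue.
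\end{proof}

\claim{Seventh}{{\rm(a)} implies {\rm(c)}.}

\begin{proof}
Let $\L$ be admissible with center $\theta$, and let $x$ be the member with $\theta\in P_x^\circ$. By the Fourth and Sixth Claims, $\L$ has a nonzero section. Any nonzero section is nonzero at some member $y$. By Proposition~\ref{cones}(1), $\theta\in P_y$, and the section is nonzero at the specialization of $y$ having $\theta$ in the relative interior of its polytope. That specialization is $x$. So evaluation at $x$ is injective.
\end{proof}

\claim{Eighth}{{\rm(d)} implies {\rm(a)}.}

\begin{proof}
On the chart defined by a section of $\L(l,a)$ we have
\[
A_\chi=\varinjlim_jH^0\big(\S,\L(jl,ja+\chi)\big).
\]
These pairs are admissible for large $j$. So $\dim A_\chi\leq1$, and the Sixth Claim applies.

Suppose $P_x^\circ\cap P_y^\circ\cap\Omega\neq\emptyset$ for distinct members $x,y$. Take $\L$ with center a rational point of this set. Then arbitrarily high powers of $\L$ have two sections with the distinct nonvanishing loci $\St(x)$ and $\St(y)$, contrary to (d).

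Suppose next that a rational $\theta\in\Omega$ lies in the polytope of no member, and take $\L$ with center $\theta$. The sheaf $\O_\S$ has a finite filtration in which each quotient $\mathcal G$ is a torsion-free coherent sheaf on the reduced closure of some member $y$. A segment from a point of $P_y\cap\Omega$ to $\theta$ leaves $P_y$ at a point of $P_w^\circ$, for some $w\leq y$. Then $\chi_w\notin C_y$ by \eqref{chi}. Restriction to $\St(w)$ embeds $H^0(\mathcal G\otimes\L^j)$ in the part of weight $j\chi_w$ of a finite graded module over the ring of the closure of $y$. The weights of this module lie at bounded distance from $C_y$, so that part vanishes for large $j$. Hence $H^0(\S,\L^j)=0$ for large $j$, contrary to (d).

The finitely many $P_y$ thus cover $\Omega$. By Proposition~\ref{cones}(3), so do the $P_y^\circ$. Hence $\S_{\rm red}$ is continuous, and has multiplicity one on every chart it meets. As $\dim A_\chi\leq1$, we conclude that $\S=\S_{\rm red}$.
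\end{proof}

Since (c) clearly implies (d), Theorem~\ref{rigid} is proved.

\section{Limits of linear series}

\subsection{Degenerations}

If $X$ is integral, $\Omega$ is a point and a continuous linear series is a single series. If all geometric fibers are integral, $\M$ is a $\Gm$-gerbe over the moduli space of series, so $G^r_p(\X/B)$ is that space. For smooth curves it is the classical scheme of linear series.

\begin{prop}\label{limits}
Let $B$ be the spectrum of a discrete valuation ring $R$ with fraction field $K$ and algebraically closed residue field. Suppose $\X_K$ is geometrically integral, and let $x_K=(F_K,V_K)$ be a series on it. Then $x_K$ extends to a unique family $\S$ of continuous linear series. The members of its special fiber are exactly the nondegenerate limits of $x_K$ over discrete valuation rings dominating $R$. The image in $Q$ of the special fiber of $S$ is the set of limits of the points of $\mathbf P(V_K)\subseteq Q_K$.
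\end{prop}

\begin{proof}
The extension exists and is unique by Theorem~\ref{main}. By flatness, $S$ is the closure of $\mathbf P(V_K)$ in $H$. Given a nondegenerate limit over a ring $R'$, lift a regular section of it. This gives an $R'$-point of $H$ whose generic point, and hence whose special point, lies in $S$. Conversely, every closed point of the special fiber of $S$ is reached by such an $R'$-point. The last assertion holds because $H\to Q$ is proper.
\end{proof}

\begin{rem}\label{conic}
Let smooth plane conics degenerate to a double line, and take $r=1$ and sheaves of degree one. The spaces $Q$ and $H$ still make sense. By duality $Q=\Hilb^1_{\X/B}=\X$. Each of its sheaves has $h^0=2$, so $H=\X$. The flat limit in $H$ of the unique pencil of degree one is therefore the double line. So limits need not be reduced when the fibers are not.
\end{rem}

\subsection{Review}

Let now $X=X_1\cup X_2$ be the union of two smooth curves meeting at one node $P$, with local parameters $\xi$ and $\eta$ there. Let $p$ correspond to degree $d\geq0$. We recall the construction in \cite{ENR}.

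Let $J$ parameterize invertible sheaves of bidegree $(d,0)$. Let $T=T_0\cup\dots\cup T_d$ be a chain of rational curves, with $T_i$ joining points $N_i$ and $N_{i+1}$. The complement of $N_{i-1}$ and $N_{i+1}$ in $T_{i-1}\cup T_i$ is $T(i)=\Spec k[u,v]/(uv)$, where we set $u=0$ if $i=0$ and $v=0$ if $i=d+1$. The family of twisters $\F$ is a family of subsheaves of $\O_{X_1}\oplus\O_{X_2}(dP)$ parameterized by $T$. Over $T(i)$ it is generated near $P$ by
\[
\epsilon_1=(\xi^i,\,v\eta^{-i})\quad\text{and}\quad\epsilon_2=(u\xi^{i-1},\,\eta^{1-i}).
\]

Let $H'$ be the scheme of triples $(L,t,V)$, with $L\in J$, $t\in T$ and $V\subseteq H^0(L\otimes\F_t)$ of dimension $r+1$. An element $\lambda\in\Gm$ acts by $(u,v)\mapsto(\lambda^{-1}u,\lambda v)$ and $V\mapsto(1,\lambda)V$. Let $\rho_1,\rho_2$ be the projections to the two summands. The orbit of $V$ begins, as $\lambda\to0$, at $\rho_1V\oplus\ker(\rho_1|_V)$, and ends at $\ker(\rho_2|_V)\oplus\rho_2V$; see \cite{ENR}, Prop.~3.1.

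By \cite{ENR}, \S\S4--5, their moduli space $G'$ is an open subscheme of the Hilbert scheme of $\Gm$-invariant subschemes of $H'$. Its $k$-points are the nodal chains $C$ of orbit closures, each beginning where the preceding one ends, which run from a point over $N_0$ to a point over $N_{d+1}$.

\subsection{Second main theorem}

\begin{thm}\label{compare}
Discarding the degenerate series defines an isomorphism of schemes $G'\to G^r_p(X)$.
\end{thm}

\begin{proof}
The sheaves $L\otimes\F_t$ map $J\times(T-\{N_0,N_{d+1}\})$ to the stack of torsion-free, rank-one sheaves. This map is clearly smooth at invertible sheaves. At the other sheaves, the miniversal deformation ring is a power series ring over $k[[u,v]]/(uv)$; here $u,v$ deform the stalk through the relations $\eta\epsilon_1=v\epsilon_2$ and $\xi\epsilon_2=u\epsilon_1$, and the other variables give the locally trivial deformations (\cite{CKV}, \S3). So $J\times T$ is miniversal there, and the map is smooth.

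Let $\Gm^2$ act by scaling the two summands. Its orbits are the isomorphism classes, and its stabilizers are the automorphism groups. So the quotient is an open substack. It contains every sheaf of degree $d$ having a regular section. Hence $\M_X=[H^\circ/\Gm^2]$, where $H^\circ\subseteq H'$ is the nondegenerate locus.

Given a chain $C$, let $C_\alpha$ and $C_\beta$ be the first and last components along which $V$ moves. Then $C^\circ:=C\cap H^\circ$ is the subchain from $C_\alpha$ to $C_\beta$, with its two ends removed. By Propositions~\ref{window} and \ref{cones}, its polytopes are segments laid end to end, together with their common endpoints, and the two outer endpoints are not in $\Omega$. So $C^\circ$ is continuous in our sense. Restriction to $H^\circ$ therefore defines a morphism $\Psi\colon G'\to G^r_p(X)$.

Conversely, by the same propositions, a continuous series is a chain of orbits in $H^\circ$ whose two outer limits are degenerate. The initial limit lies over some $N_i$ and has $\rho_2V=0$. The only way to prolong the chain to $N_0$ is by a copy of $T_0\cup\dots\cup T_{i-1}$ with $(L,V)$ constant. The other end is symmetric. So $\Psi$ is bijective on $k$-points.

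It remains to show that $\Psi$ is \'etale. Let $R$ be an Artin local $k$-algebra with residue field $k$. We must show that each flat invariant deformation of $C^\circ$ over $R$ extends uniquely to $C$. Let $C^-$ and $C^+$ be the open subsets of $C$ where $\rho_1|_V$ and $\rho_2|_V$, respectively, are injective. Then $C=C^-\cup C^\circ\cup C^+$, the intersection $C^-\cap C^+$ is contained in $C^\circ$, and $C^-\cap C^\circ$ is the open orbit of $C_\alpha$. By symmetry, it is enough to extend deformations uniquely from this orbit to $C^-$.

Near $C^-$, write $V$ as the graph of a map $\varphi$ defined on $V_1:=\rho_1V$. The action fixes $(L,V_1)$ and scales $\varphi$. A deformation of the orbit is the orbit of an $R$-point $(L,V_1,t,\varphi)$. If $C_\alpha$ begins over $N_i$, then $t=(u_0,v_0)\in T(i)(R)$ with $u_0$ nilpotent.

Let $T':=(T_0\cup\dots\cup T_{i-1})-\{N_i\}$, which is empty if $i=0$. Let $z$ be the function on $T'$ equal to $1/u$ on $T_{i-1}$ and to zero on the other components. Define $\Gamma\subseteq(T'\cup T(i))\times\Spec R[\lambda]$ by
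\begin{equation}\label{gamma}
u\lambda=u_0,\quad v=v_0\lambda\quad\text{over }T(i);\qquad\lambda=u_0z\quad\text{over }T'.
\end{equation}
Since $u_0v_0=0$, the two descriptions agree and $\Gamma$ is flat over $R$.

For a point $(t',\lambda)$ of $\Gamma$ we have $(1,\lambda)\F_t\subseteq\F_{t'}$. Indeed, over $T(i)$ the generators $\epsilon_1(t),\epsilon_2(t)$ go to $\epsilon_1(t'),\lambda\epsilon_2(t')$. Over $T'$ they go to multiples of the section $(\xi^{i-1},z\eta^{1-i})$ of $\F$. So $(t',\lambda)\mapsto(L,V_1,t',\lambda\varphi)$ maps $\Gamma$ to $H'\times\Spec R$. It identifies the closed fiber with $C^-$, and thus gives the required extension.

For uniqueness, let $\mathcal C$ be any flat invariant deformation of $C^-$. As $H^0(\O_{C^-})=k[\lambda]$ and $H^1(\O_{C^-})=0$, we have $H^0(\O_{\mathcal C})=R[\lambda]$, with $\lambda$ of weight one. The map $(L,V_1)$ is invariant and its image is one point, so it is constant. The map $\varphi$ has weight one, so it is $\lambda$ times a constant. Over $T(i)$, the functions on $\mathcal C$ of weights zero and one form $R$ and $R\lambda$. Over $T'$, the function $\lambda$ is a function of weight one on $T'\times\Spec R$, hence a multiple of $z$. So $\mathcal C$ satisfies equations of the form \eqref{gamma}. It is therefore the extension constructed above from its point $\lambda=1$, and rescaling $\lambda$ makes that point the given one.
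\end{proof}

\begin{thebibliography}{ENR}

\bibitem[AE]{AE} O.~Amini and E.~Esteves, \emph{Tropicalization of linear series and tilings by polymatroids}, arXiv:2405.04306.

\bibitem[BCW]{BCW} L.~Battistella, F.~Carocci and J.~Wise, \emph{Vector bundles on Olsson fans}, preprint, 2026.

\bibitem[CKV]{CKV} S.~Casalaina-Martin, J.~L.~Kass and F.~Viviani, \emph{The local structure of compactified Jacobians}, Proc. London Math. Soc. \textbf{110} (2015); arXiv:1107.4166.

\bibitem[EGA]{EGA} A.~Grothendieck and J.~Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique} III, IV, Publ. Math. IH\'ES, 1961--1967.

\bibitem[EH]{EH} D.~Eisenbud and J.~Harris, \emph{Limit linear series: basic theory}, Invent. Math. \textbf{85} (1986), 337--371.

\bibitem[ENR]{ENR} E.~Esteves, A.~Nigro and P.~Rizzo, \emph{Continuous linear series}, arXiv preprint, October 2025.

\bibitem[Fu]{Fu} S.~Fujishige, \emph{Submodular functions and optimization}, 2nd ed., Elsevier, 2005.

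\bibitem[HKT]{HKT} P.~Hacking, S.~Keel and J.~Tevelev, \emph{Compactification of the moduli space of hyperplane arrangements}, J. Algebraic Geom. \textbf{15} (2006); arXiv:math/0501227.

\bibitem[HS]{HS} M.~Haiman and B.~Sturmfels, \emph{Multigraded Hilbert schemes}, J. Algebraic Geom. \textbf{13} (2004), 725--769.

\bibitem[Kap]{Kap} M.~Kapranov, \emph{Chow quotients of Grassmannians I}, Adv. Soviet Math. \textbf{16} (1993); arXiv:alg-geom/9210002.

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Hulls and husks}, arXiv:0805.0576.

\bibitem[Laf]{Laf} L.~Lafforgue, \emph{Chirurgie des grassmanniennes}, CRM Monograph Series 19, AMS, 2003.

\bibitem[LO]{LO} M.~Lieblich and B.~Osserman, \emph{Universal limit linear series and descent of moduli spaces}, arXiv:1708.00451.

\bibitem[Os1]{Oss1} B.~Osserman, \emph{A limit linear series moduli scheme}, Ann. Inst. Fourier \textbf{56} (2006); arXiv:math/0407496.

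\bibitem[Os2]{Oss2} B.~Osserman, \emph{Limit linear series for curves not of compact type}, arXiv:1406.6699.

\bibitem[St]{St} B.~Sturmfels, \emph{Gr\"obner bases and convex polytopes}, University Lecture Series 8, AMS, 1996.

\end{thebibliography}

\end{document}
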